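\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\kk}{\mathbf k}\newcommand{\bbq}{\bar{\mathbf Q}_l}
\newcommand{\cU}{\mathcal U}\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}\newcommand{\fA}{\mathfrak A}
\newcommand{\Gm}{\mathbf G_m}\newcommand{\bA}{\mathbf A}\newcommand{\bS}{\mathbf S}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\pr}{pr}
\newcommand{\sub}[1]{\medskip\noindent\textbf{#1.}\ }
\title{Tangent cones and the generalized Springer correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

\sub{0.1} Let $\kk$ be an algebraic closure of $\mathbf F_p$ and let $G$ be a connected reductive group over $\kk$, with Lie algebra $\fg$. Let $\cU\subset G$ be the unipotent variety and $\cN\subset\fg$ the nilpotent variety. We write $\fA_G$, $\fA_\fg$ for the sets of simple $G$-equivariant perverse sheaves on $\cU$, $\cN$, up to isomorphism.

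Lusztig \cite{L1} divided $\fA_G$ into blocks and indexed each block by the irreducible representations of a relative Weyl group. The last cases in which this indexing was not explicit were two blocks for $E_6$, $p\ne3$, and two blocks for $E_8$, $p=3$. The first pair is treated in \cite{L6}. The answer for the second pair was conjectured there and proved by Hetz \cite{H}.

The second pair exists only because $p$ is bad, and this raises the question of how the theory on $\cU$ is related to the theory on $\cN$. For good $p$, Springer \cite{S2} gave an equivariant homeomorphism between the two varieties. For bad $p$ there is none: $\cU$ carries additional local systems, while $\cN$ can have additional orbits (for $F_4$, $p=2$, there are $20$ unipotent classes and $22$ nilpotent orbits). Some links are known. Clarke and Premet \cite{CP} partition both varieties into matching pieces, which are unions of orbits. Lusztig \cite[3.3]{L4} defines an injection from unipotent classes to nilpotent orbits by comparing two lists of Springer representations, obtained case by case. The Springer correspondence for $\cN$ in bad characteristic was determined by Xue for classical types \cite{X1} and for $G_2,F_4$ \cite{X2}.

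We show that the degeneration of $G$ to its tangent space at $1$ can replace Springer's homeomorphism, for every $G$ and every $p$.

\sub{0.2} Our result on orbits is the following (Theorem 5.4).

(a) \emph{The tangent cone at $1$ of the closure of a unipotent class $C$ is the closure of a single nilpotent orbit $\tau(C)$, taken with a multiplicity which is a power of $p$. The map $\tau$ is injective and preserves dimensions and closure relations. It coincides with Lusztig's injection.}

\sub{0.3} We deduce 0.2(a) from a result on sheaves (Theorem 5.2). Let $\sigma(A)$ be the specialization of $A\in\fA_G$ to the tangent space, as defined in 1.1.

(a) \emph{$\sigma(A)$ is simple or zero, and which of these occurs depends only on the block of $A$. The $A$ with $\sigma(A)\ne0$ are carried bijectively onto $\fA_\fg$. This bijection comes from an equivalence between a direct factor of the equivariant derived category of $\cU$ and the whole equivariant derived category of $\cN$, compatible with parabolic induction.}

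Thus the additional local systems on $\cU$ make up whole blocks which vanish in the limit. The additional orbits on $\cN$ bring no new simple objects: they appear because the support of a sheaf can shrink in the limit. The two $E_6$ blocks of 0.1 survive and the two $E_8$ blocks vanish (see 6.3).

\sub{0.4} We now describe the proof. Each $\mathbf Z$-grading of $\fg$ gives a supply of complexes on the total space of the degeneration. In \S2 we show that morphisms between these complexes are the same on every fibre. In \S3 we show that their summands on $\cU$ form a union of blocks, and in \S4 that their summands on $\cN$ exhaust $\fA_\fg$. In \S5 hyperbolic localization shows that the remaining blocks specialize to zero.

Several tools are borrowed. Specialization to the normal cone is due to Verdier \cite{V}. The functors attached to a grading are modelled on those of Lusztig \cite{L3}. The orthogonality 1.3(c) is of the kind studied by Rider and Russell \cite{RR}. Our arguments do not distinguish types, but they use the facts quoted in 1.3 and 1.4, some of which were proved case by case. We do not obtain a complete list of the surviving blocks for exceptional groups in bad characteristic.

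\sub{0.5} \emph{Notation.} We fix a prime $l\ne p$ and ignore Tate twists. $D_H(X)$ is the bounded $H$-equivariant constructible derived category with $\bbq$-coefficients, and $\Hom^*(K,K')=\bigoplus_n\Hom(K,K'[n])$. Complexes on closed subvarieties are extended by zero. We write $K\approx K'$ if $K$ is isomorphic to a shift of $K'$. We say that $A$ \emph{occurs} in $K$ if a shift of $A$ is a direct summand of $K$. A \emph{Kummer system} is a local system of rank $1$ on $\Gm$ of finite order prime to $p$. Centralizers and stabilizers are taken reduced, and $A(x)$ is the group of components of $Z_G(x)$. We denote by $\cB$ the flag variety and by $\bA$ the affine line, with coordinate $t$.

A complex is called \emph{geometric} if its simple perverse constituents are of geometric origin \cite[6.2.4]{BBD}. This property is preserved by the usual functors, and the decomposition theorem applies to simple geometric objects. The elements of $\fA_G,\fA_\fg$ are geometric since their local systems have finite monodromy.

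\section*{Contents}
\noindent 1. Preliminaries.\\ 2. A constancy property.\\ 3. Blocks on the unipotent variety.\\ 4. Sheaves on the nilpotent variety.\\ 5. The main result.\\ 6. Final comments.

\section*{1. Preliminaries}

\sub{1.1} Let $Z$ be an affine variety with a base point, whose ideal is $\mathfrak m$. We set
\[\wt Z=\operatorname{Spec}\kk[Z][t,t^{-1}\mathfrak m].\]
This is a variety over $\bA$. Over $t\ne0$ it is $Z\times\Gm$, and its fibre at $t=0$ is the scheme-theoretic tangent cone of $Z$. The construction is functorial. It preserves closed imbeddings, open imbeddings and smooth maps, and it takes products to products over $\bA$. For a vector space $E$ with base point $0$ we identify $\wt E=E\times\bA$ by $(v,t)\mapsto(v/t,t)$.

Subvarieties of $G$ will have base point $1$. The group $G$ acts on $\wt G$ by conjugation, and the fibres of $\wt G$ at $t=1$ and $t=0$ are $G$ and $\fg$. For $K\in D_G(\wt G)$ we write $K_t$ for the restriction to the fibre at $t$. Let
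\[j:G\times\Gm\to\wt G,\qquad i:\fg\to\wt G\]
be the inclusions. If $U$ is a maximal unipotent subgroup, then $G\cdot\wt U$ is closed, being the image of $G\times^B\wt U$, $B=N_G(U)$, under a proper map. Hence it equals $\wt\cU$, and its points over $t=0$ form $\cN$. For $A\in\fA_G$ we set
\[\sigma(A)=\bigoplus_\cK i^*j_{!*}(A\boxtimes\cK[1])[-1],\]
the sum being over the Kummer systems. Each term is a perverse sheaf on $\cN$, by \cite[4.1.12]{BBD}.

\sub{1.2} Let $Q$ be a parabolic subgroup with Levi subgroup $M$ and unipotent radical $U_Q$. Inverse image under $\wt Q\to\wt M$, followed by direct image under $G\times^Q\wt Q\to\wt G$ and the shift $[2\dim U_Q]$, defines a functor
\[\Ind:D_M(\wt M)\to D_G(\wt G).\]
It commutes with restriction to fibres. On the fibres we get parabolic induction for the group and for the Lie algebra, again denoted $\Ind$. Its left adjoint $\res$ is restriction to $Q$ (or $\Lie Q$) followed by direct image with compact supports to $M$ (or $\Lie M$). An element of $\fA_G$ or $\fA_\fg$ is \emph{cuspidal} if it is killed by $\res$ for all $Q\ne G$.

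\sub{1.3} We need two known facts about $\cU$.

(a) \emph{Each $A\in\fA_G$ is a direct summand of $\Ind A_M$ for a pair $(M,A_M)$, unique up to conjugacy, with $A_M\in\fA_M$ cuspidal. The complex $\Ind A_M$ is a semisimple perverse sheaf with endomorphism algebra $\bbq[N_GM/M]$.}

See \cite[6.5, 9.2]{L1}. The summands of $\Ind A_M$ form the \emph{block} of $(M,A_M)$. The block with $M$ a maximal torus is called principal.

(b) \emph{Let $A\in\fA_G$ be cuspidal, with support the closure of the class of $u$. Then $Z_G(u)^0$ is unipotent modulo the connected centre of $G$, and $A$ is clean, that is, its restriction to the boundary of the class is zero.}

See \cite[2.8]{L1} for the first assertion. For the second see \cite[23.1]{L2}, with the restrictions on $p$ removed by \cite{O}, \cite{L5}. We show:

(c) \emph{If $A\in\fA_G$ is cuspidal and $A'\in\fA_G$, $A'\ne A$, then $\Hom^*(A,A')=\Hom^*(A',A)=0$. If $G$ is semisimple, then $\Hom^*(A,A)=\bbq$.}

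If $A'$ is not cuspidal, then $\Hom^*(A,A')=0$ by (a) and adjunction. If $A'$ is cuspidal, then $A$ and $A'$ are clean, as are their duals. So $\Hom^*(A,A')$ vanishes unless they come from the same class. In that case it is $H^*_{Z_G(u)^0}(\mathrm{pt})\otimes\Hom_{A(u)}(\mathcal E,\mathcal E')$, where $\mathcal E,\mathcal E'$ are the stalks at $u$; here $A(u)$ acts trivially on the first factor, by (b). This gives the assertions about $\Hom^*(A,A')$ and $\Hom^*(A,A)$. The remaining one follows by Verdier duality.

\sub{1.4} By \cite{HS} and the references there (see also \cite[2.3]{L4}), $G$ has finitely many orbits on $\cN$, and for $x$ in an orbit $O$ the Springer fibre $\cB_x$ has dimension $\dim\cB-\frac12\dim O$. Equivalently, $\dim(O\cap\Lie U)=\frac12\dim O$. We show:

(a) \emph{If $F\in\fA_\fg$ is not cuspidal, then $F$ occurs in $\Ind F_M$ for some $Q\ne G$ and some $F_M\in\fA_{\Lie M}$.}

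Let $O$ be a nilpotent $G$-orbit and let $y$ lie in a nilpotent $M$-orbit $O'$. Choose $U\subset Q$ and consider the part of $O\cap\Lie U$ lying over $O'\cap\Lie U$. Comparing dimensions gives
\[\dim\bigl(O\cap(y+\Lie U_Q)\bigr)\le\tfrac12(\dim O-\dim O').\]
So $\res$ is right t-exact on $D_G(\cN)$. By Braden's theorem (recalled in 5.1), $\res$ is Verdier dual to the same functor for the opposite parabolic. Hence it is t-exact, and $\Ind$ is left t-exact.

If $\res F\ne0$, choose a simple quotient $F_M$ of it. By adjunction there is a nonzero map $F\to\Ind F_M$. The target is a semisimple complex in nonnegative perverse degrees, so $F$ is a direct summand of it. This proves (a).

\sub{1.5} A \emph{datum} is a pair $(\lambda,a)$, where $\lambda:\Gm\to G$ is a cocharacter and $a\ge1$ is an integer. Let $\fg=\bigoplus_n\fg_n$ be the grading defined by $\lambda$. Let $P\supset L$ be the parabolic and Levi subgroups with Lie algebras $\fg_{\ge0}$, $\fg_0$. Choose a maximal torus $T\subset L$. The root subgroups for the roots $\alpha$ with $\langle\alpha,\lambda\rangle\ge a$ generate a normal subgroup $U_{\ge a}$ of $P$; similarly we have $U_{>a}$.

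The quotient $U_{\ge a}/U_{>a}$ is a product of root subgroups on all of which $\lambda$ has weight $a$. So it has a unique $\lambda$-equivariant isomorphism with $\fg_a$ whose differential at $1$ is the identity. By uniqueness this isomorphism is $L$-equivariant. We obtain a $P$-equivariant homomorphism
\[\rho:U_{\ge a}\to\fg_a,\]
where $P$ acts on $\fg_a$ through $L$.

Recall that a closed $T$-stable subgroup of a unipotent subgroup $U$ normalized by $T$ is, as a variety, the product of the root subgroups which it contains. In such coordinates $\rho$ is a projection. It induces $\wt\rho:\wt U_{\ge a}\to\fg_a\times\bA$, which at $t=0$ is the linear projection $\fg_{\ge a}\to\fg_a$.

\section*{2. A constancy property}

\sub{2.1} Fix a datum. We define
\[r:D_G(\wt G)\to D_L(\fg_a\times\bA),\qquad r(K)=\wt\rho_!(K|_{\wt U_{\ge a}}).\]
For $\cF\in D_L(\fg_a)$, let $I(\cF)\in D_G(\wt G)$ be the direct image, under the proper map $G\times^P\wt U_{\ge a}\to\wt G$, of the complex defined by $\wt\rho^*(\cF\boxtimes\bbq)$. Both constructions commute with restriction to fibres, and we write $r_t,I_t$ for the resulting functors. Thus for $x\in\fg_a$,
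\[r_1(K)_x=R\Gamma_c(\rho^{-1}(x),K),\qquad r_0(K)_x=R\Gamma_c(x+\fg_{>a},K).\]
Since $\wt\rho$ is smooth, adjunction gives, up to a shift of degrees,
\[\Hom^*(K,I(\cF))=\Hom^*(r(K),\cF\boxtimes\bbq).\tag{a}\]
The same formula holds on each fibre, compatibly with restriction.

Now suppose that $\cF$ is a simple geometric perverse sheaf. By the decomposition theorem, $I(\cF)$ and all $I_t(\cF)$ are semisimple complexes. Let $\bS=\bS_G$ be the set of simple perverse sheaves on $\wt G$ which occur in some such $I(\cF)$, for some datum. They are supported on $\wt\cU$, and $\bS$ is stable under Verdier duality.

A nonzero geometric complex on $\fg_a$ has a nonzero map to a shift of a simple geometric perverse sheaf. So (a) implies:

(b) \emph{Let $K$ be a geometric equivariant complex on the fibre at $t$. Then $r_t(K)=0$ for all data if and only if $\Hom^*(K,S_t)=0$ for all $S\in\bS$.}

\sub{2.2} We show:

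(a) \emph{Let $(\lambda,a)$, $(\lambda',a')$ be data and let $\cF'\in D_{L'}(\fg'_{a'})$. Then $r(I'(\cF'))$ is the inverse image of a complex on $\fg_a$.}

Here primes indicate objects attached to the second datum. Let $\pr:\fg_a\times\bA\to\fg_a$ be the projection. The assertion is that $\pr^*\pr_*K\to K$ is an isomorphism for $K=r(I'(\cF'))$. This can be checked without equivariance, and it is preserved by extensions.

After conjugation we may assume that $\lambda,\lambda'$ take values in one maximal torus $T$. Choose a Borel subgroup $B$ with $T\subset B\subset P$. By base change, $K$ is a direct image with compact supports from
\[\{(gP',y)\in G/P'\times\wt U_{\ge a}\ ;\ g^{-1}yg\in\wt U'_{\ge a'}\}.\]
We stratify this variety by the $B$-orbits on $G/P'$. It is enough to treat one stratum.

Write the orbit as $V\dot wP'$, where $V\subset B$ is a product of root subgroups mapping isomorphically onto it. Replacing the second datum by its conjugate under $\dot w$, we may assume that $\dot w=1$. Let $H=U_{\ge a}\cap U'_{\ge a'}$. This is the product of the root subgroups common to the two groups, and $\Lie H$ is the intersection of their Lie algebras. Hence the stratum is $V\times\wt H$, by $(v,y)\mapsto(vP',vyv^{-1})$.

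Let $E\subset\Lie H$ be the sum of the root spaces which lie in $\fg_a$ or in $\fg'_{a'}$. Let $e:E\to\fg_a$, $e':E\to\fg'_{a'}$ be the projections. In root coordinates we have $\wt H=E\times\kk^n\times\bA$ for some $n$, and the two maps $\wt\rho,\wt\rho'$ send $(y,z,t)$ to $(e(y),t)$, $(e'(y),t)$. So the contribution of the stratum is, up to shift,
\[(\phi_!\phi'^*\cF')\boxtimes\bbq,\]
where $\phi,\phi'$ are defined on $V\times E$ by $\phi(v,y)=v\cdot e(y)$, $\phi'(v,y)=e'(y)$. This proves (a).

\sub{2.3} Let $\cD=\cD_G$ be the triangulated subcategory of $D_G(\wt G)$ generated by $\bS$. We show:

(a) \emph{For every $t$, the functor $K\mapsto K_t$ is fully faithful on $\cD$.}

It is enough to consider $\Hom^*(I'(\cF'),I(\cF))$. By 2.1(a) and 2.2(a), this has the form $\Hom^*(\mathcal G\boxtimes\bbq,\cF\boxtimes\bbq)$. Restriction to any fibre of $\bA$ identifies it with $\Hom^*(\mathcal G,\cF)$, which is the corresponding space on the fibre. This proves (a).

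Let $S\in\bS$. Then $S_t$ is a semisimple complex with only scalar endomorphisms, so it is a shift of a simple perverse sheaf. In particular $S$ is not supported on a fibre, and $S_t[-1]$ is perverse by \cite[4.1.12]{BBD}. Using (a) again we obtain:

(b) \emph{$S\mapsto S_1[-1]$ and $S\mapsto S_0[-1]$ are injective maps $\bS\to\fA_G$ and $\bS\to\fA_\fg$.}

Let $\fA'_G\subset\fA_G$ be the image of the first map. We show:

(c) \emph{For $S\in\bS$ there is a Kummer system $\cK_S$ with $j^*S\cong S_1\boxtimes\cK_S$.}

Suppose that $S$ occurs in $I(\cF)$. Let $m:\fg_a\times\Gm\to\fg_a$ be the map $(y,t)\mapsto y/t$. Since $\cF$ is equivariant for $\lambda$, the inverse image of $m^*\cF$ under $t\mapsto t^a$ is $\cF\boxtimes\bbq$. As $m^*\cF[1]$ is simple, it follows that $m^*\cF\cong\cF\boxtimes\cK$ for a Kummer system $\cK$. On $U_{\ge a}\times\Gm$ we have $\wt\rho(u,t)=(\rho(u)/t,t)$. Hence $j^*I(\cF)\cong I_1(\cF)\boxtimes\cK$, and (c) follows.

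\sub{2.4} Let $Q,M$ be as in 1.2. We show:

(a) \emph{If $S\in\bS_M$, then $\Ind S$ is a direct sum of shifts of elements of $\bS_G$.}

Suppose that $S$ occurs in $I(\cF)$ for a datum $(\lambda,a)$ of $M$. Choose a cocharacter $\mu$ of the centre of $M$ which has positive weights on $\Lie U_Q$. For large $n$, the datum $(\lambda+n\mu,a)$ of $G$ has the same $L$ and the same space of weight $a$ as the given one. Its groups $P$ and $U_{\ge a}$ are obtained from those in $M$ by multiplying by $U_Q$. So $\Ind I(\cF)$ is, up to shift, the complex $I(\cF)$ for the new datum. This proves (a).

\section*{3. Blocks on the unipotent variety}

\sub{3.1} We say that $K\in D_G(\cU)$ is \emph{null} if $r_1(K)=0$ for every datum. We show:

(a) \emph{If $K\in D_M(\cU_M)$ is null, then $\Ind K$ is null.}

Fix a datum of $G$. As in 2.2, we may assume that $\lambda$ takes values in a maximal torus of $M$, and we compute $r_1(\Ind K)$ by stratifying $G/Q$ into Bruhat cells. After conjugating $Q$, a stratum has the form $V\times H$ with $H=U_{\ge a}\cap Q$. Its map to $\fg_a$ factors through $1\times\rho:V\times H\to V\times\fg_a$.

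We have $H=H_1\times H_2$ as a variety, where $H_1=H\cap M$ and $H_2=H\cap U_Q$. The complex on the stratum is the inverse image of $K|_{H_1}$. The map $\rho|_H$ is the product of $\rho|_{H_1}$ and $\rho|_{H_2}$, which take values in independent subspaces of $\fg_a$. Now $H_1$ is the group $U_{\ge a}$ for the datum $(\lambda,a)$ of $M$, so $\rho_!(K|_{H_1})=0$. By the K\"unneth formula the stratum contributes zero. This proves (a).

\sub{3.2} We show:

(a) \emph{Each block of $\fA_G$ is either contained in $\fA'_G$ or consists of null objects. The block of $(M,A_M)$ is contained in $\fA'_G$ if and only if $A_M\in\fA'_M$.}

No element of $\fA'_G$ is null, by 2.1(b). If $A_M$ is null, then so is every element of its block, by 3.1(a). Suppose that $A_M$ is not null. By 2.1(b), $\Hom^*(A_M,S_1)\ne0$ for some $S\in\bS_M$. By 1.3(c), $A_M=S_1[-1]$, so $A_M\in\fA'_M$. By 2.4(a), the whole block lies in $\fA'_G$. This proves (a).

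The principal block lies in $\fA'_G$, since for a torus $r_1$ is the stalk at $1$.

Let $D'$, $D''$ be the triangulated subcategories of $D_G(\cU)$ generated by $\fA'_G$ and by $\fA_G-\fA'_G$. By (a) and 2.1(b), there are no nonzero morphisms from $D''$ to $D'$. Both subcategories are stable under Verdier duality, so there are none in the other direction. Hence:

(b) \emph{$D_G(\cU)=D'\oplus D''$, and $K\mapsto K_1$ is an equivalence $\cD\to D'$.}

\section*{4. Sheaves on the nilpotent variety}

\sub{4.1} We show:

(a) \emph{For any $x\in\cN$ there is a datum such that $x\in\fg_a$ and $Z_L(x)$ meets every component of $Z_G(x)$.}

Let $Z=\{(g,z)\in G\times\Gm\ ;\ \Ad(g)x=zx\}$. Since there are finitely many nilpotent orbits, each is stable under scalars, so $Z\to\Gm$ is surjective. Let $T'$ be a maximal torus of $Z$. Then $T'\to\Gm$ is surjective and $Z^0=Z_G(x)^0T'$. By the conjugacy of maximal tori, the normalizer $N'$ of $T'$ in $Z_G(x)$ meets every component of $Z_G(x)$.

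The group $N'$ acts on the cocharacters of $T'$ through a finite group and preserves their degree in $\Gm$. Summing over an orbit we get an $N'$-invariant cocharacter $z\mapsto(\lambda(z),z^a)$ with $a\ge1$. Then $x\in\fg_a$ and $N'\subset L$. This proves (a).

Let $G\times\Gm$ act on $\cN$ by $(g,z)y=z^{-a}\Ad(g)y$, with $a$ as above. The stabilizer of $x$ is a semidirect product of $Z_G(x)$ and $\Gm$, with group of components $A(x)$. It follows that:

(b) \emph{Each $F\in\fA_\fg$ is equivariant for $G\times\Gm$, where $\Gm$ acts by a sufficiently divisible power of the scalar action.}

\sub{4.2} We show:

(a) \emph{An element of the Grothendieck group of $D_G(\cN)$ which is killed by $r_0$ for all data is zero.}

First let $F\in\fA_\fg$, let $(\lambda,a)$ be a datum and let $x\in\fg_a$. We claim that $r_0(F)_x$ and $F_x$ define the same virtual representation of the group of components of $Z_L(x)$. Their difference is $R\Gamma_c(Y,F)$, where $Y=(x+\fg_{>a})-\{x\}$.

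The action $y\mapsto z^{-a}\Ad(\lambda(z))y$ of $\Gm$ on $Y$ has finite stabilizers and commutes with $Z_L(x)$. After replacing $z$ by a power, $F|_Y$ is equivariant for $Z_L(x)\times\Gm$, by 4.1(b). The compactly supported cohomology of $[Y/\Gm]$ with coefficients in $F$ is finite dimensional. In the Gysin sequence for $Y\to[Y/\Gm]$ it appears twice, with opposite signs. So $R\Gamma_c(Y,F)$ is zero as a virtual representation, which proves the claim.

Now let $c=\sum n_F[F]\ne0$. Choose $x$ in an orbit which is open in the union of the supports of the $F$ with $n_F\ne0$. The stalk of $c$ at $x$ is a nonzero virtual representation of $A(x)$. Choose a datum as in 4.1(a). By the claim, $r_0(c)$ has nonzero stalk at $x$. This proves (a).

\medskip\noindent\textbf{Proposition 4.3.} \emph{Every $F\in\fA_\fg$ is of the form $S_0[-1]$ with $S\in\bS$.}

\medskip
We argue by induction on $\dim G$. Let $\bar G$ be the quotient of $G$ by its maximal central torus. The map from $\cN$ to the nilpotent variety of $\bar G$ is proper and bijective, and it identifies the simple equivariant perverse sheaves. It also identifies the complexes $I_0(\cF)$, since a datum $(\lambda,a)$ may be replaced by $(n\lambda,na)$ and then lifted from $\bar G$ to $G$. So we may assume that $G$ is semisimple.

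If $F$ is not cuspidal, the result follows from 1.4(a), the induction hypothesis and 2.4(a). Suppose that $F$ is cuspidal. Let $\bS_c$ be the finite set of all $S\in\bS$ such that $S_1[-1]$ is cuspidal. By 1.3(c) and 2.3(a), for $S\in\bS_c$ and $S'\in\bS-\{S\}$ we have
\[\Hom^*(S_0,S_0)=\bbq,\qquad\Hom^*(S_0,S'_0)=0.\tag{a}\]

Let $S'\in\bS-\bS_c$. By 1.3(a) and 3.2(a), $S'_1$ occurs in $\Ind S''_1$ for some $M\ne G$ and some $S''\in\bS_M$. By 2.4(a) and 2.3(b), $S'$ occurs in $\Ind S''$. So $S'_0$ occurs in $\Ind S''_0$. Since $F$ is cuspidal, adjunction gives
\[\Hom^*(F,S'_0)=0\qquad(S'\in\bS-\bS_c).\tag{b}\]

For $S\in\bS_c$, the space $V_S=\Hom^*(F,S_0)$ is a finitely generated module over $H^*_G(\mathrm{pt})$. Elements of positive degree act on it as zero, by (a). So $V_S$ is finite dimensional, and we can form the distinguished triangle
\[F\to\bigoplus_{S\in\bS_c}V_S^*\otimes S_0\to F'\to\]
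whose first arrow is the canonical one. By (a) and (b), $\Hom^*(F',S'_0)=0$ for all $S'\in\bS$. By 2.1(b), $r_0(F')=0$ for all data. By 4.2(a), the class of $F'$ in the Grothendieck group is zero. Hence $[F]$ is a linear combination of the classes $[S_0]$, $S\in\bS_c$. Since $F$ and the $S_0[-1]$ are simple, $F$ is one of the $S_0[-1]$. The proposition is proved.

\section*{5. The main result}

\sub{5.1} We recall Braden's theorem \cite{Br}, in the form given in \cite{R}. Let $\Gm$ act on an affine variety $X$. Let $\iota^\pm:X^\pm\to X$ be the attracting and repelling subvarieties, and let $p^\pm:X^\pm\to X^{\Gm}$ be the limit maps. If the inverse image of a complex $K$ under the action map is the external product of a local system of rank $1$ on $\Gm$ with $K$, then
\[p^+_!\iota^{+*}K\cong p^-_*\iota^{-!}K.\]

Fix a datum, an element $A\in\fA_G$ and a Kummer system $\cK$. Put $K=A\boxtimes\cK$. We show:

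(a) $r_0(i^*j_*K)\cong\pr_!r(j_!K)[1]$.

Let $\Gm$ act on $\wt G$ so that on $G\times\Gm$,
\[z(g,t)=(\lambda(z)g\lambda(z)^{-1},z^at).\]
The repelling subvariety, and hence the fixed point set, lies in the fibre $t=0$. Let $\Omega$ be the big cell of $G$ for a maximal torus containing the image of $\lambda$. Then $\wt\Omega$ is an open $\Gm$-stable neighbourhood of this fibre, so it contains the attracting subvariety.

Let $x_\alpha$ be the root coordinates on $\Omega$, and let $\chi_1,\chi_2,\dots$ be a basis of characters of the torus. The functions $x_\alpha/t$, $(\chi_k-1)/t$, $t$ imbed $\wt\Omega$ as an open subset of an affine space. The group $\Gm$ acts on the corresponding coordinate lines with weights $\langle\alpha,\lambda\rangle-a$, $-a$, $a$. So the fixed point set is $\fg_a$, the attracting subvariety is $\wt U_{\ge a}$, and $p^+=\pr\circ\wt\rho$.

We have $\iota^{-!}j_*K=0$, because $i^!j_*=0$. By Braden's theorem, $\pr_!r(j_*K)=0$. Applying $\pr_!r$ to the triangle $j_!K\to j_*K\to i_*i^*j_*K$ gives (a).

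Next we show:

(b) \emph{We have $j_!K=j_*K$, except when $A=S_1[-1]$ and $\cK=\cK_S$ for some $S\in\bS$.}

If $A\notin\fA'_G$, then $A$ is null, by 3.2(a). The fibre of $r(j_!K)$ at $t\ne0$ is obtained from $r_1(A)$ by a scalar change of variable, so $r(j_!K)=0$.

If $A=S_1[-1]$ and $\cK\ne\cK_S$, then $K\approx j^*S\otimes\cK'$ for a nontrivial Kummer system $\cK'$. By 2.2(a), $r(S)=\mathcal G\boxtimes\bbq$ for some $\mathcal G$. So $\pr_!r(j_!K)\approx\mathcal G\otimes R\Gamma_c(\Gm,\cK')=0$.

In both cases (a) shows that $r_0(i^*j_*K)=0$ for all data. By 2.1(b) and 4.3, the complex $i^*j_*K\in D_G(\cN)$ has no nonzero map to a shift of a simple perverse sheaf. Hence it is zero. This proves (b).

\medskip\noindent\textbf{Theorem 5.2.} (a) \emph{The subset $\fA'_G$ of $\fA_G$ is a union of blocks and contains the principal block. We have $\sigma(A)=0$ for $A\notin\fA'_G$, and $\sigma$ restricts to a bijection $\fA'_G\to\fA_\fg$.}

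(b) \emph{We have $D_G(\cU)=D'\oplus D''$, where $D'$, $D''$ are generated by $\fA'_G$ and its complement. There is a t-exact equivalence $D'\to D_G(\cN)$ which takes $A\in\fA'_G$ to $\sigma(A)$. These equivalences, for $G$ and its Levi subgroups, commute with $\Ind$.}

(c) \emph{For every $A\in\fA_G$, every datum and every $x\in\fg_a$,}
\[H^*_c(x+\fg_{>a},\sigma(A))\cong H^*_c(\rho^{-1}(x),A).\]

\medskip
By 5.1(b), every term in the definition of $\sigma(A)$ is zero, except when $A=S_1[-1]$ and $\cK=\cK_S$. In that case $j_{!*}(A\boxtimes\cK[1])=S$, by 2.3(c), so $\sigma(A)=S_0[-1]$. Now (a) follows from 2.3(b), 3.2(a) and 4.3.

By 2.3(a) and 4.3, $K\mapsto K_0$ is an equivalence $\cD\to D_G(\cN)$. Composing it with the inverse of the equivalence in 3.2(b) gives the equivalence in (b). It is t-exact because it matches the simple perverse sheaves. It commutes with $\Ind$, by 1.2 and 2.4(a).

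In (c), both sides are zero if $A\notin\fA'_G$. If $A=S_1[-1]$, then $r_0(S_0)\cong r_1(S_1)$, by 2.2(a). The theorem is proved.

\sub{5.3} By 5.2(b) and 1.4(a), an element of $\fA_\fg$ is cuspidal exactly when it is $\sigma(A)$ with $A\in\fA'_G$ cuspidal. So 1.3(a) and 1.3(c) hold with $\cN$ in place of $\cU$, and $\sigma$ respects the indexing of each surviving block by the irreducible representations of $N_GM/M$. A cuspidal element of $\fA_\fg$ is orthogonal to every complex supported on the boundary of its orbit, hence is clean.

\medskip\noindent\textbf{Theorem 5.4.} \emph{Let $C$ be a unipotent class of $G$.}

(a) \emph{The tangent cone of $\bar C$ at $1$ is irreducible. As a set it is the closure of a nilpotent orbit $\tau(C)$ with $\dim\tau(C)=\dim C$, and $\sigma(IC(\bar C))=IC(\overline{\tau(C)})$.}

(b) \emph{The map $\tau$ is injective. If $C'\subset\bar C$, then $\tau(C')\subset\overline{\tau(C)}$.}

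(c) \emph{The multiplicity of the tangent cone along $\tau(C)$ is a power of $p$.}

(d) \emph{$C$ and $\tau(C)$, with their constant local systems, have the same Springer representation. Thus $\tau$ is the map of \cite[3.3]{L4}.}

\medskip
Here $IC$ denotes the perverse intersection cohomology complex with constant coefficients. Let $X$ be the closure of $C\times\Gm$ in $\wt G$. Its fibre $X_0$ at $t=0$ is the tangent cone of $\bar C$, and it has pure dimension $\dim C$.

The lowest cohomology sheaf of $IC(X)$ contains the constant sheaf of $X$. So $IC(X)$ has nonzero stalk at every point of $X_0$. By 5.1(b), $IC(X)$ belongs to $\bS$. Hence $\sigma(IC(\bar C))=IC(X)_0[-1]$ is a simple perverse sheaf with support $X_0$. So $X_0$ is the closure of one orbit. The irreducible local system on this orbit contains the constant sheaf, hence is constant. This proves (a).

In (b), injectivity follows from (a) and 5.2(a). The second assertion holds because tangent cones respect inclusions.

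We prove (c). Let $Y\to X$ be the normalization. The multiplicity is $\sum_De_Df_D$, where $D$ runs over the prime divisors of $Y$ above $X_0$, $e_D$ is the valuation of $t$ along $D$, and $f_D$ is the degree of $D\to X_0$. The generic rank of $IC(X)$ along $X_0$ is the sum of the separable degrees of the maps $D\to X_0$. By (a) this rank is $1$. So there is only one $D$, and $f_D$ is a power of $p$.

Suppose that a prime $q\ne p$ divides $e_D$. A Kummer system $\cK$ of order $q$ becomes unramified along $D$. Then $j_{!*}(IC(\bar C)\boxtimes\cK[1])$ is nonzero along $X_0$, contrary to 5.1(b). This proves (c).

We prove (d). Let $u\in C$ and $x\in\tau(C)$. By (a), the Springer fibres $\cB_u,\cB_x$ have the same dimension $d$. By \cite[2.3]{L4}, the images of $H_{2d}(\cB_u)$ and $H_{2d}(\cB_x)$ in $H_{2d}(\cB)$ are irreducible submodules for the Weyl group, and they are the two representations to be compared.

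Choose a smooth irreducible curve mapping to $X$, whose generic point goes to $C\times\Gm$ and which has a point going to $x$. The Springer fibres form a closed subvariety of the product of $\cB$ with this curve. After a finite base change, a $d$-dimensional component of the geometric generic fibre specializes to an effective cycle supported in $\cB_x$, with the same nonzero class in $H_{2d}(\cB)$. So the two irreducible submodules meet, and therefore coincide. The theorem is proved.

\section*{6. Final comments}

\sub{6.1} Let $A\in\fA_G$ be given by a local system $\mathcal E$ on a class $C$. We show:

(a) \emph{If the monodromy group of $\mathcal E$ has order prime to $p$, then $\sigma(A)\ne0$ and its support is $\overline{\tau(C)}$.}

We use the notation of the proof of 5.4(c). The inertia group at $D$ acts on $\mathcal E$ through its tame quotient. It acts on the Kummer system attached to a character $\chi$ of that quotient by $\chi^{e_D}$. So $\mathcal E\boxtimes\cK$ has nonzero inertia invariants for a suitable $\cK$. The corresponding term of $\sigma(A)$ is then nonzero along $\tau(C)$. This proves (a).

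\sub{6.2} In the opposite direction we show:

(a) \emph{If $u\in C$ acts nontrivially on the stalk $\mathcal E_u$, then $\sigma(A)=0$.}

The stalk of $I_1(\cF)$ at $u$ is the cohomology of $\{gP\ ;\ g^{-1}ug\in U_{\ge a}\}$ with coefficients in a complex obtained from $\cF$. The element $u$ fixes each point $gP$ of this variety. It acts trivially on the stalks of the complex, since $U_{\ge a}$ is connected and acts trivially on $\fg_a$. So $u$ acts unipotently on the cohomology. It has finite order, hence acts trivially. Thus $A$ does not occur in any $I_1(\cF)$, and (a) follows from 5.2(a).

\sub{6.3} The two $E_6$ blocks of 0.1 come from cuspidal local systems of order $3$ on the regular class of a Levi subgroup of type $A_2A_2$, with $p\ne3$. By 6.1(a) and 3.2(a) they survive. This includes the bad prime $p=2$.

The two $E_8$ blocks come from the nontrivial local systems on the regular class of a Levi subgroup of type $E_6$, with $p=3$. For $u$ in that class, the group of components of the centralizer is generated by the image of $u$ \cite{S1}. By 6.2(a) and 3.2(a) these blocks vanish. So the two pairs, although they lead to the same numerical problem in \cite{L6}, lie on opposite sides of the decomposition 5.2(b).

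\sub{6.4} If $p$ is good, then $\fA_G$ and $\fA_\fg$ have the same number of elements, by \cite{S2}. So every block survives. If $p=2$ and $G$ is adjoint of type $B$, $C$ or $D$, then $\fA_\fg$ is in bijection with the irreducible representations of the Weyl group \cite{X1}. So only the principal block survives.

For exceptional groups in bad characteristic, 3.2(a) reduces the question to the cuspidal objects. We have not decided it for those of them, not coming from a Levi subgroup of classical type, to which neither 6.1(a) nor 6.2(a) applies.

\end{document}
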